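# Longest-in-System Needs Exponential Queues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Longest-in-System (LIS) is the rule under which every link of a packet network forwards its oldest packet. Andrews et al. (FOCS 1996) proved that LIS keeps queues bounded in every network against every adversary of rate $r<1$. Their bound is exponential in the size of the network, and they left open whether a polynomial bound holds.

We show that no polynomial bound holds at any positive rate. For every $r\in(0,1)$ we construct constant-degree networks with $m$ edges in which LIS builds queues of size $(1-r)^{-m/200}$, although the whole network receives only one packet per $1/r$ steps. This matches the upper bound $(1-r)^{-m}$ up to the constant in the exponent. We also prove a lower bound of $2^{\Omega(m^{1/8})}$ for every deterministic greedy rule that decides locally from the packets' pasts.

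## 1 Introduction

Adversarial queueing theory, introduced by Borodin et al. [6], asks what a packet network can guarantee without a statistical model of its traffic. An adversary injects packets and chooses their routes, subject only to a bound $r<1$ on the rate at which it demands each link. When several packets wait for a link, a protocol decides which one goes first.

Perhaps the most natural choice is the packet that has been in the network longest. Andrews et al. [2] showed that this rule, LIS, keeps queues bounded in every network. They showed the same for three other rules, and proved that each of those three can need exponentially large queues. For LIS they obtained an exponential upper bound only. To our knowledge it has remained open since then whether the queues and delays of LIS are polynomial in the size of the network.

On acyclic networks the answer is yes [1]. Andrews and Zhang [4] forced delays exponential in the length of the routes, but their networks are exponentially large too. The question is therefore whether cycles allow a small network to imitate a large one.

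We answer it with a construction that has a parallel in the work of Censor-Hillel, Haeupler, Hershkowitz and Zuzic [8] on noisy radio networks. In their *local synchronization*, every node works for its most delayed neighbor, and the running time is governed by the longest *blaming chain*: a sequence of events each of which holds up the next. They prove that all such chains are short. We let every link work for its most delayed packet, and choose routes that create one very long chain. The chain spends $\beta>1/r$ steps on each packet, so the network falls steadily behind the injections.

Three obstacles separate this plan from a lower bound.

1. A locally synchronized link stays idle until its oldest packet arrives. LIS instead lets younger packets through, and a packet that gets ahead leaves the chain. Whenever a packet has to wait, we must therefore supply an older packet for it to wait behind.

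2. The chain is exponentially longer than the network is large, so it must reuse every link many times. Yet no route may visit a node twice, and different uses of a link must not interfere.

3. A protocol other than LIS may serve a queue in any order. It can then keep a few packets moving until they have no unvisited links left.

### 1.1 Our Contributions

We give three lower bounds, one for each obstacle.

1. **Dense Networks.** As a warmup we show that LIS needs queues of size $2^{\Omega(\sqrt m)}$ on networks with $m$ edges. This already answers the question of [2]. We group packets into overlapping *convoys* so that LIS coincides with the locally synchronized schedule. (Section 5.1)

2. **Bounded-Degree Networks.** We improve the bound to $(1-r)^{-m/200}$ on networks with in- and out-degree at most 4. By the upper bound of [2], the worst-case queue size of LIS is thus $(1-r)^{-\Theta(m)}$, with absolute constants in the exponent. (Sections 5.2 and 6)

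3. **General Protocols.** We show that no deterministic greedy rule based on the timestamps, hop counts and past routes of the packets reaching a link has polynomial queues. (Section 5.3)

## 2 Related Work

### 2.1 Bounds for LIS

Andrews et al. [2] bound the queues of LIS by a function exponential in the maximum route length $d$. The closest earlier lower bound is that of Andrews and Zhang [4]. It shows that an exponential dependence on $d$ is necessary, but it gives nothing superpolynomial in $m$. Adler and Rosén [1] proved that on an acyclic network, delays and queues are linear in the length of the network's longest path. Our networks must therefore contain cycles.

LIS gives each packet a fixed priority. Cidon et al. [9] showed that fixed priorities can be slow for a static batch of packets on routes that are not shortest paths. Boyar et al. [7] recently studied greedy forwarding on line networks through competitive analysis.

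### 2.2 Other Protocols

Shortest-in-System, Farthest-to-Go and Nearest-to-Source are stable in every network but can need exponential queues [2]. FIFO can be unstable at arbitrarily small rates [5]. Weinard [13] proved exponential lower bounds for a general class of rules that use no timing information. Our third result is complementary: it allows the packets' full timing histories but no knowledge of their remaining routes.

Polynomial bounds are known for a randomized protocol [2] and for a deterministic protocol that inspects routes [3]. Lotker, Patt-Shamir and Rosén [11] observed that if a protocol ignores remaining routes, the adversary may construct them piece by piece. We use this observation in Section 5.3.

### 2.3 Blaming Chains

We take the terms local synchronization and blaming chain from [8]. We do not need the tail bounds of that paper, because we compute the chain lengths exactly. Blaming chains are related to the older delay sequences of packet routing, used for instance by Ranade [12]. The spacing of our convoys is the familiar pattern of exponentially spaced checkpoints, as in the exponential histograms of Datar et al. [10].

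## 3 Model and Assumptions

**Networks.** A network is a directed graph with $m$ edges, each with an initially empty queue. Every packet is injected with a *route*, a directed path that repeats no node. In step $t$, newly injected packets first join the queues of their first edges. Each edge may then forward one packet, which at time $t+1$ enters its next queue or is absorbed. The *delay* of a packet is its absorption time minus its injection time. A queue of size $q$ forces some delay to be at least $q$.

**Adversaries.** An *$(r,b)$-adversary* injects, in any $\Delta$ consecutive steps, at most $r\Delta+b$ packets whose routes contain any given edge. Our adversaries obey the stronger condition that they inject at most $r\Delta+b$ packets altogether. We fix $r\in(0,1)$. Unless stated otherwise, asymptotic notation and the phrase "sufficiently large" may depend on $r$.

**Protocols.** A protocol is *greedy* if every edge with a nonempty queue forwards a packet. LIS is the greedy protocol that forwards a packet with the earliest injection time. Ties never arise in our lower bounds for LIS.

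The *history* of a packet consists of its injection time and place, its rank among the packets injected at that time and place, and the edges it has crossed together with their crossing times. A deterministic protocol is *local and historic* if the choice of an edge in step $t$ depends only on the network, the edge, $t$, and the histories, at entry, of the packets that have entered its queue so far. Examples are LIS, FIFO, Shortest-in-System, and any deadline rule based on injection times and hop counts.

**Schedules.** Consider packets $0,1,2,\dots$ with given routes, and call $v$ *older* than $u$ if $v<u$. A *schedule* specifies the step $T(u,e)$ in which $u$ crosses each edge $e$ of its route. These steps increase along each route, and no two packets cross the same edge in the same step. Packet $u$ *waits* at $e$ in the steps strictly between its previous crossing and $T(u,e)$.

**Definition 1 (Shielded Schedule).** A schedule is *shielded* if, in every step in which a packet waits at an edge, an older packet crosses that edge.

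## 4 Techniques Overview and Our Formal Results

In a locally synchronized schedule, every edge serves its packets from oldest to youngest, each as early as possible. Let $e^-$ be the edge before $e$ on the route of $u$, and let $u^-$ be the packet that uses $e$ just before $u$, if there is one. Then
$$T(u,e)=1+\max\{T(u,e^-),\,T(u^-,e)\}.$$
Each crossing can thus blame an earlier crossing of the same packet or of the same edge, and its time is determined by the longest chain of such blames. We choose routes for which this schedule is both slow and shielded. Our first result is the following.

**Theorem 1.** *For all sufficiently large $m$ there is a network with at most $m$ edges on which an $(r,1)$-adversary forces LIS to have queue size and delay $2^{\Omega(\sqrt m)}$.*

**Convoy Intuition:** Packet $i$ leads a convoy of packets $i,i+1,i+2,\dots$ that cross one edge back to back, starting at time $\beta i$. Packet $i+1$ then walks to another edge and starts its own convoy at time $\beta(i+1)$. These moves form the long blaming chain.

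A packet $j$ far back in convoy $i$ crosses at time $\beta i+(j-i)$. By then all convoys up to number $i+(j-i)/\beta$ have started, and $j$ is shielded if it joins the back of one of them. Each such move shrinks the distance between $j$ and its leader by a constant factor. With $N$ packets in total, $O(\beta\log N)$ convoys therefore bring any packet to the front.

The warmup joins every two convoy edges by a separate path, which is the source of the square root. Our main theorem removes it.

**Theorem 2.** *For all sufficiently large $m$ there is a network with at most $m$ edges, and with in- and out-degrees at most 4, on which an $(r,1)$-adversary forces LIS to have queue size and delay at least $(1-r)^{-m/200}$.*

**Moving Convoy Intuition:** We arrange the network in levels and let each convoy travel. It climbs the levels, picking up a longer tail at each one. It then descends and drops each packet at the level where that packet joined. Only edges within a level or between adjacent levels are needed.

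Our last theorem does not assume that old packets go first.

**Theorem 3.** *For all sufficiently large $m$ there is a network with at most $m$ edges and a value $b=O(m^{1/8})$ with the following property. For every deterministic greedy protocol that is local and historic, some $(r,b)$-adversary forces queue size and delay $2^{\Omega(m^{1/8})}$.*

**Substitution Intuition:** A greedy edge chooses which packet to forward, but not when to forward one. We can therefore reproduce the traffic of Theorem 1 by sending whichever packet comes out to the place where LIS's packet would have gone. To keep routes simple, we occasionally replace a packet by a new one, and we run each convoy on an edge that few of its members have visited.

## 5 Exponential Queues in Small Networks

All three constructions use two lemmas. The first turns a shielded schedule into an execution of LIS, by injecting each packet wherever the schedule has it at its injection time.

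**Lemma 1.** *Consider a shielded schedule and integers $t_0<t_1<\cdots$, where $t_u$ is at least the step of the first crossing of $u$. Delete the crossings of each packet $u$ before step $t_u$, and inject $u$ at time $t_u$ with the rest of its route, if any remains. Then LIS performs exactly the remaining crossings at their scheduled times.*

*Proof.* Suppose that the two agree before step $t$, and let $u$ be the oldest packet in the queue of an edge $e$. If the schedule does not forward $u$ in step $t$, then $u$ is between two of its crossings in the full schedule, so it waits at $e$. Some packet $v<u$ therefore crosses $e$ in step $t$. Since $t_v<t_u\le t$, this crossing was not deleted. Hence $v$ is in the queue, contradicting the choice of $u$. So the schedule forwards $u$, as LIS does. ∎

The second lemma describes the convoys. Fix integers $B,K\ge2$ and $h\ge1$. For an integer $x\ge0$, define
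$$\nu(x)=\max\{\ell\le h: B^\ell \text{ divides } x\},\qquad \lambda(x)=\min\{\ell\ge0: x<KB^\ell\}.$$

**Definition 2 (Leader).** For $0\le i\le j<B^h$, we call $i$ a *leader* of $j$ if $j-i<KB^{\nu(i)}$, or equivalently if $\lambda(j-i)\le\nu(i)$.

Both $0$ and $j$ are leaders of $j$. The numbers that have $i$ as a leader form an interval starting at $i$, which we call *convoy $i$*.

**Lemma 2.** *Let $i<i'$ be consecutive leaders of $j$. Put $\delta=i'-i$, $\ell=\lambda(j-i)$ and $\ell'=\lambda(j-i')$. Then:*

*(a) either $\ell'=\ell$ and $\delta=B^\ell$, or $\ell'=\ell-1$ and $\delta=cB^{\ell-1}$ for some $c\in\{1,\dots,B\}$;*

*(b) if $\ell\ge1$, then $j-i'\ge(K-1)\delta/B$.*

We prove Lemma 2 in Appendix A.

### 5.1 Warmup: Dense Networks

Set $R=\lceil 2/r\rceil$ and $\beta=2R$. The network $G_M$ contains $M$ node-disjoint edges called *gates*. From the head of each gate to the tail of each other gate runs a *connector*, a path of $\beta-2$ edges with its own interior nodes. Thus $G_M$ has at most $\beta M^2$ edges, and every sequence of distinct gates determines a route.

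*Proof of Theorem 1.* Take $B=2$, $K=2\beta-1$ and $M=\beta(h+1)$, and use packets $0,\dots,N-1$ with $N=2^h$. Label the gates by $\{0,\dots,h\}\times\mathbb Z_\beta$, and give convoy $i$ the gate
$$\bigl(\nu(i),\ \lfloor i/2^{\nu(i)+1}\rfloor \bmod \beta\bigr).$$
Packet $j$ visits the gates of its leaders in increasing order of leader. Two leaders of $j$ with the same value $\nu$ differ by a nonzero multiple of $2^{\nu+1}$ that is smaller than $K2^\nu<\beta2^{\nu+1}$. Their gates are therefore distinct, and the route repeats no node.

Schedule packet $j$ to cross the gate of its leader $i$ in step
$$\tau(i,j)=\beta i+(j-i),$$
and to traverse connectors without waiting. Convoy $i$ uses its gate only during $[\beta i,\ \beta i+K2^{\nu(i)})$. These intervals are disjoint for convoys with the same value of $\nu$, since such convoys start at least $\beta2^{\nu+1}$ steps apart. Hence no gate, and therefore no connector edge, is used twice in one step.

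We check that the schedule is shielded. Let $i<i'$ be consecutive leaders of $j$, with $\delta$ and $\ell$ as in Lemma 2. Packet $j$ reaches the gate of $i'$ at time $\tau(i,j)+\beta-1$. It waits there for
$$w=\tau(i',j)-\tau(i,j)-(\beta-1)=(\beta-1)(\delta-1)$$
steps. If $\ell=0$, then $\delta=1$ and $w=0$. Otherwise $w\le(K-1)\delta/2$, and Lemma 2(b) applies. In both cases
$$0\le w\le j-i'. \tag{1}$$
So packets $j-w,\dots,j-1$ belong to convoy $i'$. They cross its gate in exactly the steps in which $j$ waits.

Apply Lemma 1 with $t_j=Rj\ge\tau(0,j)$. These injections define an $(r,1)$-adversary, and they all occur before time $RN$. Packets $N/2,\dots,N-1$ belong to convoy $N/2$, which starts at time $\beta N/2=RN$. At that time, therefore, $N/2$ packets are in a network with $O(h^2)$ edges, and some queue has size $\Omega(2^h/h^2)$. Taking $h$ as large as the bound of $m$ edges allows gives $h=\Theta(\sqrt m)$. ∎

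### 5.2 Bounded-Degree Networks

We now prove Theorem 2. Let $\rho=(1-r)/r$. Besides $B$ and $K$ we use a block size $g$ and a path length $P$, chosen as follows.

- If $r<8/9$, take $B=2$, $g=1$, $P=\lceil2\rho\rceil$ and $K=2P+7$.
- If $r\ge8/9$, take $K=2$, $P=1$, $B=\lfloor 1/(4\rho)\rfloor$ and $g=4B$.

In both cases $\min(B,K)=2$, $P\ge1$, and
$$(P+3)B=(K-1)g,\qquad P+1\ge2\rho g,\qquad B^{1/K}\ge(1-r)^{-1/33}. \tag{2}$$
In the first case, the last inequality follows from $K\le9/r$ and $\ln\frac1{1-r}\le2.5r$. In the second it follows from $\frac1{1-r}<4B+5\le B^4$.

**The network.** There are nodes $U_{k,a}$ and $W_{k,a}$ for every *level* $0\le k\le h$ and every $a\in\mathbb Z_K$. For every $a$ we include the following edges, keeping one copy of any repeated edge:

- $U_{k,a}\to W_{k,a}$, for all $k$;
- $U_{k-1,Ba}\to U_{k,a}$ and $W_{k,a}\to W_{k-1,Ba}$, for $k\ge1$;
- the *transfer edges* $W_{k,a}\to U_{k,a+1}$ and $W_{k,a}\to U_{k-1,Ba+c}$, for $k\ge1$ and $1\le c\le B$;
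- a *delay path* of $P$ edges from $W_{0,a}$ to $U_{0,a+1}$, with its own interior nodes.

Since $\min(B,K)=2$, the expression $Ba+c$ takes at most two values modulo $K$ for each $a$. Likewise, each residue arises as $Ba$ for at most two values of $a$, and as $Ba+c$ for at most two values of $a$. Hence all in- and out-degrees are at most 4, and there are at most $6K(h+1)+KP$ edges.

When $B^k$ divides $i$, we write $U_k(i)$ and $W_k(i)$ for the level-$k$ nodes with $a\equiv i/B^k \pmod K$.

**The routes.** Let $J=B^h$. There are $gJ$ packets, and packet $u$ belongs to *block* $j=\lfloor u/g\rfloor$. For each leader $i$ of $j$, in increasing order, packet $u$ follows the *tour*
$$U_\ell(i),\,U_{\ell+1}(i),\dots,U_{\nu(i)}(i),\,W_{\nu(i)}(i),\dots,W_{\ell+1}(i),\,W_\ell(i),\qquad \text{where }\ell=\lambda(j-i).$$
By Lemma 2(a), the end of one tour is joined to the start of the next by a transfer edge if $\ell\ge1$, and by a delay path if $\ell=0$. The route ends at $W_0(j)$.

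**The schedule.** Define start times by $S_0=0$ and
$$S_{i+1}=S_i+g+P+1+2\nu(i).$$
On tour $i$, packet $u$ has *offset* $x=u-gi$. It leaves $U_k(i)$ in step $S_i+k+x$, and it is at $W_k(i)$ at time $S_i+2\nu(i)+1-k+x$. It waits nowhere except at the first node of a tour.

The next two lemmas show that these rules define a shielded schedule.

**Lemma 3.** *No route repeats a node, and no two packets leave the same node in the same step.*

**Lemma 4.** *On every tour after its first, a packet reaches the first node no later than it is scheduled to leave it. In every step in which it waits there, an older packet crosses the edge it is waiting for.*

*Proof of Lemma 3.* Block $j$ visits $U_k(i)$ and $W_k(i)$ on tour $i$ exactly when
$$B^k\text{ divides }i\quad\text{and}\quad 0\le j-i<KB^k. \tag{3}$$
For fixed $j$ and $k$, the values of $i/B^k$ satisfying (3) lie among $K$ consecutive integers, so they are distinct modulo $K$. Thus no $U$- or $W$-node is repeated. No delay path is repeated either, since each is entered from its own $W$-node.

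By (3), the packets that use a level-$k$ node on tour $i$ have offsets below $gKB^k$. They leave it in distinct steps of the interval
$$[\,S_i,\ S_i+2\nu(i)+1+gKB^k\,).$$
A later tour $i''$ through the same node has $i''\ge i+KB^k$. Hence $S_{i''}\ge S_i+2\nu(i)+(g+P+1)KB^k$, which is past this interval. Finally, at most one packet enters a delay path in each step, and none waits on it. ∎

*Proof of Lemma 4.* Let $u$ belong to block $j$, and use the notation of Lemma 2. Let $x'=u-gi'$ be the offset of $u$ on tour $i'$. Its offset on tour $i$ is $x'+g\delta$.

If $\ell=0$, then $i'=i+1$, and $u$ reaches $U_0(i')$ at time
$$S_i+2\nu(i)+1+(x'+g)+P=S_{i'}+x'.$$
This is exactly its scheduled departure.

Now let $\ell\ge1$. The packet reaches $U_{\ell'}(i')$ at time $S_i+2\nu(i)+2-\ell+x'+g\delta$, and it is scheduled to leave in step $S_{i'}+\ell'+x'$. Since $B^\ell$ divides $i$ and $\delta\le B^\ell$, we have $\nu(i+a)=\nu(a)$ for $0<a<\delta$. Therefore
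$$S_{i'}-S_i=\delta(g+P+1)+2\nu(i)+2\sum_{0<a<\delta}\nu(a),$$
and the waiting time is
$$w=\delta(P+1)+2\sum_{0<a<\delta}\nu(a)+\ell+\ell'-2\ \ge\ 0.$$
To bound $w$ from above, note that $\sum_{0<a\le\delta}\nu(a)\le\sum_{k\ge1}\delta/B^k\le\delta$. Also $\nu(\delta)\ge\ell'$ by Lemma 2(a). The sum in $w$ is thus at most $\delta-\ell'$. Using $\ell\le\ell'+1$, then (2), and then Lemma 2(b), we obtain
$$w\le(P+3)\delta=\frac{g(K-1)\delta}{B}\le g(j-i')\le x'.$$
So packets $u-w,\dots,u-1$ lie in blocks between $i'$ and $j$. By (3), they all pass through $U_{\ell'}(i')$ on tour $i'$. They leave it by the same edge as $u$, in the $w$ steps just before $u$ does. ∎

*Proof of Theorem 2.* By Lemmas 3 and 4, the schedule is shielded. Put $t_u=h+\lceil u/r\rceil$. These times increase strictly, and any $\Delta$ consecutive steps contain at most $r\Delta+1$ of them. The first crossing of $u$ occurs by step $h+u\le t_u$, so Lemma 1 applies.

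The last packet, $u=gJ-1$, is absorbed no earlier than
$$S_{J-1}+g\ \ge\ gJ+(P+1)(J-1).$$
By (2), it is injected no later than
$$h+gJ/r\ =\ h+gJ+\rho gJ\ \le\ h+gJ+(P+1)J/2.$$
Its delay $L$ is therefore at least $(P+1)(J/2-1)-h\ge J-h-2$.

Let $h$ be the largest integer with $6K(h+1)+KP\le m$. The last packet waits at least $(L-m)/m$ steps at some edge, each behind a different older packet. All of these packets were in the network when it was injected. Some queue therefore had size at least $(L-m)/m^2$.

By (2), $J=\Omega(B^{m/(6K)})=\Omega((1-r)^{-m/198})$. Hence both $L$ and $(L-m)/m^2$ exceed $(1-r)^{-m/200}$ for sufficiently large $m$. ∎

### 5.3 General Protocols

We now prove Theorem 3, reusing $R$, $\beta$, $K$, $N=2^h$, the leaders and the times $\tau(i,j)$ from Section 5.1. Set
$$k=h+1,\qquad \varepsilon=\frac1{3kR},\qquad H=\bigl\lceil\varepsilon^{-1}\ln(8N^2)\bigr\rceil,\qquad M=2k+\frac{2kH}{\varepsilon}+1.$$
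The network is $G_M$. Since $M=O(h^4)$, it has $O(h^8)$ edges. Fix a deterministic greedy protocol that is local and historic.

We first record the traffic pattern of the warmup. A *slot* is a pair $(i,j)$ such that $i$ is a leader of $j$ and $\tau(i,j)\ge Rj$. Thus slots are the gate crossings that LIS performs in Section 5.1. Since $\tau(i,j)-Rj$ decreases with $j$, the slots of convoy $i$ are $(i,i),\dots,(i,i+n_i-1)$ for some $1\le n_i\le K2^{\nu(i)}$. We saw that $n_{N/2}=N/2$.

The *arrival time* of slot $(i,j)$ is the time at which packet $j$ enters that gate's queue in Section 5.1. By (1), it lies in $[\beta i,\tau(i,j)]$. There are two kinds of slots.

- For each $j$, the slot $(i,j)$ with least $i$ is *initial*. Its arrival time lies in $[Rj,Rj+\beta)$.
- Every other slot $(i,j)$ is *continuing*. It follows a slot $(i^-,j)$, where $i^-$ is the previous leader of $j$, and its arrival time is $\tau(i^-,j)+\beta-1$.

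*Mark* each continuing slot independently with probability $\varepsilon$. We build the injections and routes in stages $i=0,\dots,N-1$. Stage $i$ selects a gate $\sigma_i$ for convoy $i$. The *candidate* of an unmarked continuing slot $(i,j)$ is the packet that crosses $\sigma_{i^-}$ in step $\tau(i^-,j)$, which is known from an earlier stage.

**Stage $i$.**

1. Choose a gate $\sigma_i$ with two properties. First, it differs from $\sigma_{i''}$ for every $i''<i$ with $\beta i''+2n_{i''}>\beta i$. Second, for every $y\le n_i$, at most $\varepsilon y$ candidates of the first $y$ slots of convoy $i$ have already crossed it.
2. For each candidate that has not crossed $\sigma_i$, extend its route by the connector to $\sigma_i$ and by $\sigma_i$ itself. It reaches $\sigma_i$ at the arrival time of its slot. The slots of the other candidates stay empty.
3. For each initial or marked slot, inject a new packet at $\sigma_i$ at the slot's arrival time.
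4. For each positive multiple $y\le n_i$ of $1/\varepsilon$, inject a *spare* packet at $\sigma_i$ in step $\beta i+y-1$.
5. Run the protocol at $\sigma_i$ to determine when each of these packets crosses it.

A route that is never extended again ends at its last gate. Step 2 ensures that no route repeats a gate.

**Lemma 5.** *Suppose that the earlier stages were completed and that every candidate in stage $i$ has crossed at most $H$ gates. Then a gate as in Step 1 exists. It forwards a packet in each of the steps $\beta i,\dots,\beta i+n_i-1$, and all packets of the stage have crossed it by time $\beta i+2n_i$.*

**Lemma 6.** *There is a value $b=O(h)$ such that, with probability at least $1/2$, all stages are completed and any $\Delta$ consecutive steps contain at most $r\Delta+b$ injections.*

*Proof of Lemma 5.* If $i''<i$ and $\beta i''+2n_{i''}>\beta i$, then $i-i''<4\cdot2^{\nu(i'')}$. Numbers with a given value $\nu$ are at least $2^{\nu+1}$ apart, so there are at most two such $i''$ for each $\nu$. The first property thus excludes at most $2k$ gates.

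Suppose a gate violates the second property at $y$. Let $Y$ be the least power of two with $Y\ge y$. Then more than $\varepsilon Y/2$ candidates of the first $\min(Y,n_i)$ slots have crossed this gate. These candidates have made at most $HY$ gate crossings in total, so this holds for at most $2H/\varepsilon$ gates. There are $k$ possible values of $Y$. Altogether fewer than $M$ gates are excluded.

By the first property and induction on $i$, all packets of earlier stages have left $\sigma_i$ by time $\beta i$. No packet of stage $i$ arrives before that time. For $y\le n_i$, the first $y$ slots have arrival times at most $\beta i+y-1$. At most $\lfloor\varepsilon y\rfloor$ of them stay empty, and $\lfloor\varepsilon y\rfloor$ spares have been injected by then. So at least $y$ packets have entered the queue by step $\beta i+y-1$, while at most $y-1$ have left. Being greedy, the gate forwards a packet in that step.

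The stage has at most $2n_i$ packets, and all of them arrive by step $\beta i+n_i-1$. Those remaining after that step cross within $n_i$ further steps. ∎

*Proof of Lemma 6.* Reveal the marks of convoy $i$ at the start of stage $i$. Stop the construction if some packet becomes a candidate for the $H$th time. Until this happens, every candidate has crossed at most $H$ gates, so Lemma 5 applies.

After a packet crosses a gate, it can next be the candidate of at most one slot. That slot is determined before its mark is revealed. A given packet therefore becomes a candidate $H$ times with probability at most $(1-\varepsilon)^H$. Each packet is created at a slot or as a spare, and there are at most $2N^2$ such origins. The construction thus stops with probability at most $2N^2e^{-\varepsilon H}\le1/4$.

We now count the injections in an interval of $\Delta$ steps. Recall that the periods $[\beta i,\beta i+n_i)$ are disjoint for convoys with the same value of $\nu$.

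- Initial slots contribute at most $(\Delta+\beta)/R+1=\Delta/R+3$.
- Spares of convoys with the same value of $\nu$ are at least $1/\varepsilon$ steps apart. So spares contribute at most $k(\varepsilon\Delta+1)$.
- At most $k$ slots share a value of $\tau$, so at most $k\Delta$ continuing slots arrive in the interval. The number $X$ of marked ones satisfies $\mathbb E[e^X]\le e^{2\varepsilon k\Delta}$. Hence $\Pr[X>2\varepsilon k\Delta+z]\le e^{-z}$.

All injections lie in $[0,\beta N)$, so it suffices to consider $(\beta N)^2$ intervals. Take $z=\ln(4\beta^2N^2)$. With probability at least $3/4$, every interval contains at most
$$\Bigl(\frac1R+3\varepsilon k\Bigr)\Delta+k+3+z\ =\ \frac{2\Delta}{R}+k+3+z$$
injections. Since $2/R\le r$, the lemma holds with $b=k+3+z$. ∎

*Proof of Theorem 3.* Fix marks for which the conclusion of Lemma 6 holds, and inject every packet with its final route. This is an $(r,b)$-adversary.

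By induction on time, the protocol's execution agrees with the one computed in the stages. Indeed, a connector receives at most one packet per step, so a greedy protocol never delays a packet on it. The choice of a gate depends only on the histories of packets that have already entered its queue. It is therefore affected neither by later extensions of their routes nor by later stages that use the same gate.

By Lemma 5, gate $\sigma_{N/2}$ forwards $N/2$ distinct packets in $N/2$ consecutive steps. At most $rN/2+b$ packets are injected during these steps. So at least $(1-r)N/2-b$ packets were in the network when these steps began, and some queue had size $\Omega(2^h/h^8)$. Taking $h$ as large as the bound of $m$ edges allows gives $h=\Theta(m^{1/8})$. ∎

## 6 Upper Bounds

Theorem 2 is tight up to the constant 200. The matching bound is due to Andrews et al. [2]. We include a proof in our conventions so that the two bounds can be compared directly.

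**Lemma 7 ([2]).** *Against an $(r,b)$-adversary whose routes have at most $d$ edges, LIS has delay at most $\frac br\bigl((1-r)^{-d}-1\bigr)$ and queue size at most $b(1-r)^{-d}$.*

*Proof.* The packets injected up to any fixed time are finitely many and never yield to later packets, so all of them are absorbed. Let $u$ have the largest delay $L$ among them, and let $s$ be its injection time. Let $T_k$ be the time at which $u$ has crossed $k$ edges, and put $D_k=s+L-T_k$.

In steps $T_k,\dots,T_{k+1}-1$, the next edge of $u$ carries distinct packets injected in $[T_k+1-L,\,s]$. This interval has $D_k$ steps, so $T_{k+1}-T_k\le rD_k+b$. Equivalently,
$$D_{k+1}+b/r\ \ge\ (1-r)(D_k+b/r).$$
We have $D_0=L$, and $D_k=0$ at the end of the route. Hence $L+b/r\le(b/r)(1-r)^{-d}$. Up to the fixed time, a queue contains only packets injected in the last $L$ steps, so its size is at most $rL+b\le b(1-r)^{-d}$. ∎

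Since $d\le m$, the worst-case queue size of LIS over networks with at most $m$ edges and $(r,1)$-adversaries lies between $(1-r)^{-m/200}$ and $(1-r)^{-m}$ for all sufficiently large $m$.

## 7 Conclusion

We showed that LIS can be made to follow a locally synchronized schedule with an exponentially long blaming chain. This determines its worst-case queue size up to a constant in the exponent at every rate. The same traffic pattern rules out polynomial queues for all deterministic greedy protocols that are local and historic.

Several questions remain. Our adversaries use many different routes, and these are not shortest paths. We do not know whether LIS is polynomial when routes must be shortest paths. We have not optimized the exponent $1/8$ in Theorem 3. Finally, that theorem uses both greediness and locality, and it leaves open whether a deterministic protocol that never reads remaining routes can achieve polynomial queues by idling or by sharing information between edges.

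## A Consecutive Leaders

*Proof of Lemma 2.* Since $i'$ is a positive leader, $B^{\ell'}$ divides $i'$ and $\ell'<h$. Every leader $i''<i'$ of $j$ has $\nu(i'')\ge\lambda(j-i'')\ge\ell'$. It is therefore a multiple of $B^{\ell'}$, and so is at most $a=i'-B^{\ell'}$.

Suppose first that $j-a<KB^{\ell'}$. Then $a$ is a leader of $j$, so $i=a$, $\ell=\ell'$ and $\delta=B^\ell$. If $\ell\ge1$, the minimality in the definition of $\ell'$ gives $j-i'\ge KB^{\ell-1}=K\delta/B$.

Now suppose that $j-a\ge KB^{\ell'}$, that is, $j-i'\ge(K-1)B^{\ell'}$. Every leader $i''<i'$ then has $\lambda(j-i'')\ge\ell'+1$, so it is a multiple of $B^{\ell'+1}$. Let $a'$ be the largest multiple of $B^{\ell'+1}$ below $i'$. Since $B,K\ge2$,
$$j-a'<KB^{\ell'}+B^{\ell'+1}\le KB^{\ell'+1}.$$
Thus $a'$ is a leader of $j$. It follows that $i=a'$, $\ell=\ell'+1$ and $\delta=cB^{\ell'}$ with $1\le c\le B$. Finally, $j-i'\ge(K-1)B^{\ell'}\ge(K-1)\delta/B$. ∎
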